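\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\git}{/\!\!/}

\begin{document}
\title[Atomic sheaves on a double EPW sextic]{Atomic sheaves on a double EPW sextic compactify the Iliev--Manivel system to a symplectic orbifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A general double EPW sextic $X$ is covered by a ten-dimensional family of lagrangian surfaces, found by Iliev and Manivel. Let $M$ be the normalization of the component of the moduli space of semistable sheaves on $X$ which contains the topologically trivial line bundles on these surfaces. We prove that $M$ is an irreducible symplectic orbifold of dimension $20$ with second Betti number $24$. Its isotropy groups have order at most two, and it is fibered over $\PP(1^{10},2)$ by intermediate Jacobians of Gushel--Mukai threefolds. The proof transforms all the sheaves in $M$, the strictly semistable ones included, into projectively hyperholomorphic vector bundles. The local structure of $M$ is then deduced from the Hodge--Riemann relations in their Yoneda algebras.
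\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Lagrangian surfaces with a positive LLV line}
An {\em irreducible symplectic orbifold} is a compact K\"ahler space with quotient singularities, whose smooth locus is simply connected and carries a symplectic form spanning the space of holomorphic $2$-forms. The smooth ones are the irreducible holomorphic symplectic manifolds.

Markman \cite{M} and Beckmann \cite{Be} singled out a class of sheaves on such a manifold $X$, now called {\em atomic}, which resemble sheaves on a $K3$ surface. The Mukai vector of an atomic sheaf is governed by a line in the LLV lattice $\widetilde H(X,\QQ)=\QQ\alpha\oplus H^2(X,\QQ)\oplus\QQ\beta$. Markman proposed in \cite[Sec. 7.4]{M} to look for new symplectic varieties among moduli spaces of lagrangian sheaves whose line is positive. If $X$ is of $K3^{[2]}$-type, these should have $b_2\geq 24$.

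Two positive lines appear in \cite{M}. The first has square $6$ and comes from the Fano surface of a cubic threefold. Bottini proved that it leads to O'Grady's tenfold \cite{Bo1,Bo2}. The second has square $2$ and comes from the fixed surface $Z$ of the involution of a double EPW sextic. We carry out the proposal for the second line.

\subsection{The main result}
Let $A\subset\wedge^3\CC^6$ be a general lagrangian subspace and $X=X_A$ its double EPW sextic \cite{OG1}. The surface $Z$ is rigid, but it has an \'etale double cover of irregularity $10$. That cover moves in a ten-dimensional family of immersed lagrangian surfaces $\nu:\widetilde S\rightarrow X$. The relative Picard variety of the family is the integrable system of Iliev and Manivel \cite{IM}. The sheaves $\nu_*L$, $L\in\Pic^0(\widetilde S)$, are dense in an irreducible component of the moduli space of semistable sheaves with Mukai vector $2v(\OO_Z)$. Let $M_A$ be the normalization of this component.

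\begin{thm}\label{main}
For general $A$ the following hold.
\begin{enumerate}
\item $M_A$ is a projective irreducible symplectic orbifold of dimension $20$, and $b_2(M_A)=24$.
\item Every singularity of $M_A$ is of the form $\CC^{20-2b}\times(\CC^{2b}/\pm1)$ with $b\geq2$. At least $2^{20}$ singular points are isolated.
\item The support map is a lagrangian fibration $M_A\rightarrow\PP(1^{10},2)$. Its general fiber is the intermediate Jacobian of a Gushel--Mukai threefold.
\end{enumerate}
For a Zariski dense set of $A$, a twisted derived equivalence takes every polystable sheaf parametrized by $M_A$ to a projectively hyperholomorphic vector bundle on a fourfold of $K3^{[2]}$-type.
\end{thm}

The theorem is proved in Sections \ref{sec-orbifold} and \ref{sec-topology}. The variety $M_A$ is $\QQ$-factorial, terminal, and singular. Such varieties are not birational to smooth symplectic ones \cite{Na}. Hence {\em the Iliev--Manivel system has no smooth projective symplectic compactification}. We do not determine whether all singular points of $M_A$ are isolated, nor whether the moduli space has other components.

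\subsection{Method of proof and earlier work}
We specialize $X$ so that it has a lagrangian fibration, and apply the fiberwise Fourier--Mukai transform. This strategy is Bottini's \cite{Bo1,Bo2}, and our stability argument uses O'Grady's suitable polarizations \cite{OG2}. A curvature inequality of Verbitsky then bounds $ch_4$ of a stable lagrangian sheaf, and atomic sheaves attain the bound. Consequently all semistable limits are Cohen--Macaulay and transform to projectively hyperholomorphic bundles (Proposition \ref{prop-inequality}).

The deformation space of such a bundle is the cone of square-zero classes in $\Ext^1$ \cite{V1,MO}. At a stable point the reduced cone is a union of linear spaces, by Verbitsky \cite{V2}. The singularities of $M_A$ lie at strictly semistable points, where the analogous statement fails already on a $K3$ surface. We show that for a sum of two distinct stable sheaves a branch of the moduli space normalizes to a linear space, or its quotient by an involution, provided the Yoneda product $\wedge^2\Ext^1\rightarrow\Ext^2$ is injective at its general point (Proposition \ref{prop-cone}). No classification of the singular members of the family of surfaces is needed.

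Guo and Liu constructed twenty-dimensional families of atomic sheaves on double EPW sextics \cite{GL}. Bottini and Carini study deformations of direct sums of stable sheaves via the Yoneda product \cite{BC}. Sacc\`a \cite{Sa} and Liu, Liu, and Xu \cite{LLX} compactify lagrangian fibrations by the minimal model program, which does not identify the singularities. The latter obtain a $42$-dimensional symplectic variety with $b_2\geq24$. In contrast, smooth irreducible holomorphic symplectic manifolds of high dimension have $b_2\leq23$ \cite{FWZ}.

\section{The cone of square-zero classes}
This section is linear algebra. We develop a Hodge theory for the commutator with a square-zero element, and use it to describe components of the cone of such elements.

\subsection{Hodge--Riemann algebras}
\begin{defi}\label{def-HR}
A {\em Hodge--Riemann algebra} is a finite dimensional graded associative algebra $\A=\oplus_{i=0}^4\A^i$ with a central element $L\in\A^2$, a linear form $\tau:\A^4\rightarrow\CC$ vanishing on graded commutators, and a degree preserving antilinear map $*$, such that:
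\begin{enumerate}
\item $(uv)^*=(-1)^{|u||v|}v^*u^*$, $u^{**}=(-1)^{|u|}u$, and $L^*=L$.
\item $\langle y,z\rangle:=\tau(yz^*L)$ is a positive definite hermitian form on $\A^1$.
\item $\tau(uu^*)<0$ for every non-zero $u\in\A^2$ which is {\em primitive}, meaning that $\tau(u\xi L)=0$ for all $\xi\in\A^0$.
\end{enumerate}
\end{defi}

Set $C:=\{x\in\A^1:x^2=0\}$. For $x\in C$ the graded commutators $d:=[x,\bullet]$ and $d':=[x^*,\bullet]$ are square-zero derivations, and $\tau$ vanishes on their images. They satisfy $(du)^*=-d'u^*$ and $(d'u)^*=du^*$. Hence, for $y\in\A^1$ and $\xi\in\A^0$,
\begin{equation}\label{eq-adjoint}
\langle y,d\xi\rangle=-\tau(d'y\cdot\xi^*L),\qquad
\langle y,d'\xi\rangle=\tau(dy\cdot\xi^*L).
\end{equation}
So $y\perp d\A^0$ if and only if $d'y$ is primitive, and $y\perp d'\A^0$ if and only if $dy$ is. Call $x\in C$ {\em balanced} if $x\perp d\A^0$. Define subspaces of $\A^1$ by
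\[
T_x:=\ker d\cap\ker d',\qquad K:=\ker dd'.
\]

\begin{lem}\label{lem-Hodge}
An element $x\in C$ is balanced if and only if $[x,x^*]=0$. In that case $dd'=-d'd$, the spaces $T_x$ and $K$ are $*$-invariant, $x\in T_x$, and we have orthogonal decompositions
\[
K=T_x\oplus d\A^0\oplus d'\A^0,\qquad \A^1\cap\ker d=T_x\oplus d\A^0.
\]
Moreover, $d\A^1\cap\ker d'=dd'\A^0$.
\end{lem}

\begin{proof}
Set $u:=[x,x^*]=d'x=dx^*$. Then $u^*=u$, and $\tau(u^2)=0$ as $u^2$ is $d$-exact. So $u$ is primitive if and only if it vanishes. This proves the first statement.

Let $x$ be balanced. The three summands lie in $K$ and are mutually orthogonal, by (\ref{eq-adjoint}). Let $y\in K$ be orthogonal to $d\A^0$ and $d'\A^0$. Then $d'y$ is primitive and
\[
\tau(d'y\cdot(d'y)^*)=\tau(d'y\cdot dy^*)=-\tau(dd'y\cdot y^*)=0.
\]
Hence $d'y=0$, and similarly $dy=0$. This gives the first decomposition. The second follows, since $\ker d$ is orthogonal to $d'\A^0$. Finally, if $d'dz=0$, then $z\in K$, and so $dz\in dd'\A^0$.
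\end{proof}

\subsection{The case of at most two idempotents}
Assume now that either $\A^0=\CC$, or $\A^0=\CC e\oplus\CC(1-e)$ with $e=e^2=e^*$. In the first case let $G$ be the trivial group. In the second case the derivation $\delta:=[e,\bullet]$ has eigenvalues $0,1,-1$, and we let $G=\CC^*$ act with these weights. We write $x=x_0+x_++x_-$ accordingly. The weight spaces of $\A^1$ are orthogonal, $*$ reverses weights, and a product of two elements of weight $1$ vanishes. We have
\begin{equation}\label{eq-de}
de=x_--x_+,\qquad d'e=(x_+)^*-(x_-)^*.
\end{equation}
Thus $x\in C$ is balanced if and only if $\|x_+\|=\|x_-\|$.

We say that a graded algebra $H^\bullet$ has {\em property} (I) if the product on $H^1$ is alternating and $\wedge^2H^1\rightarrow H^2$ is injective.

\begin{lem}\label{lem-flat}
Let $x$ be balanced, with $x_+\neq0$ if $G=\CC^*$. If $H^\bullet(\A,d)$ has property {\rm(I)}, then $T_x\subset C$.
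\end{lem}

\begin{proof}
Set $T:=T_x$. For $y\in T$ the square $y^2$ is $d$-exact and $d'$-closed, so it lies in $dd'\A^0$. This settles the case $\A^0=\CC$. Otherwise $y^2=q(y)\eta$, where $\eta:=dd'e$ and $q$ is a quadratic form on $T$. Note that $\tau(\eta eL)=\|d'e\|^2\neq0$. We assume $q\neq0$ and derive a contradiction.

\underline{Step 1:} We show that $\delta K\subset K$. For $y\in T$ we have $0=[y,y^2]=q(y)[y,\eta]$. So $[y,\eta]=0$ for all $y\in T$. As $[y,\eta]=-dd'\delta y$, we get $\delta T\subset K$.

Write $\delta y=m+a\,de+a'\,d'e$ with $m\in T$. Then
\[
\delta(y^2)=[\delta y,y]=[m,y]+a\,d\delta y+a'\,d'\delta y .
\]
Each term lies in $\CC\eta$. Hence $\delta\eta\in\CC\eta$. Since $\tau(\delta\eta\cdot eL)=0$, it follows that $\delta\eta=0$. Therefore $[de,\eta]=d[e,\eta]=0$, and
\[
dd'[e,de]=d\bigl([d'e,de]-[e,\eta]\bigr)=[\eta,de]=0.
\]
So $\delta(de)\in K$. Applying $*$ gives $\delta(d'e)\in K$.

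\underline{Step 2:} We thus have a weight decomposition $K=K_0\oplus K_+\oplus K_-$, and $K_0\subset T$ by (\ref{eq-de}). In particular $w:=x-x_0=x_++x_-$ belongs to $T$. Suppose that a non-zero $z\in K_+$ is orthogonal to $x_+$ and $(x_-)^*$. Then $z\in T$ and
\[
zw=z(de+2x_+)=z\cdot de=-d(ze).
\]
The elements $z$ and $w$ are linearly independent, as $x_-\neq0$. This contradicts property (I).

Hence $K_+$ is spanned by $x_+$ and $(x_-)^*$, and $K_+\oplus K_-$ has dimension at most $4$. Its intersection with $T$ has dimension at most $2$, so it is spanned by $w$ and $w^*$. Thus $T=K_0+\CC x+\CC x^*$. For $y_0\in K_0$ and $y\in T$ we have $\tau(e[y_0,y]L)=\tau([e,y_0]yL)=0$, so $K_0$ lies in the radical of $q$. Finally $q$ vanishes on $\CC x+\CC x^*$, by Lemma \ref{lem-Hodge}. So $q=0$.
\end{proof}

\begin{prop}\label{prop-cone}
Let $C_0$ be an irreducible component of $C_{red}$. If $G=\CC^*$, assume that neither $x_+$ nor $x_-$ vanishes identically on $C_0$. Assume that $H^\bullet(\A,[x,\bullet])$ has property {\rm(I)} for general $x\in C_0$. Then there is a $*$-invariant linear subspace $T\subset C_0$, such that the normalization of $C_0\git G$ is $T/\Gamma$, where $\Gamma:=\{t\in G:t^2=1,\ tT=T\}$.
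\end{prop}

\begin{proof}
A general point of $C_0$ has a balanced point $x$ in its $G$-orbit. Set $T:=T_x$. As $x$ lies on no other component, $T\subset C_0$, by Lemma \ref{lem-flat}. The Zariski tangent space of $C$ at $x$ is $T\oplus d\A^0$, which is the image of the differential of $G\times T\rightarrow C_0$. So $G\cdot T$ is dense in $C_0$. If $G$ is trivial we are done.

Let $G=\CC^*$. Polarizing $y^2=0$ gives $[y,y^*]=0$ on $T$. So all points of $T$ are balanced and have closed orbits. The homogeneous map $T\rightarrow C_0\git G$ is therefore finite and surjective.

Suppose that $y\in T$ is general and $ty\in T$. Both points are balanced, so $|t|=1$ and $T_{ty}=tT_y$. The spaces $T_y$ and $T_{ty}$ contain $T$ and have the same dimension as $T$. Hence $tT=T$. If $t\neq\pm1$, then $1,t,t^{-1}$ are distinct, so $T$ contains $x_+$, which is not balanced. Thus $T/\Gamma\rightarrow C_0\git G$ is finite and birational.
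\end{proof}

\section{Lagrangian sheaves and hyperholomorphic bundles}\label{sec-bundles}
We first choose special polarized fourfolds $(X,\lambda)$ of $K3^{[2]}$-type with $(\lambda,\lambda)=2$. On these we prove an inequality for $ch_4$, and describe the moduli space near sheaves attaining equality.

\subsection{Special fourfolds}\label{sec-special}
Let $(S,H)$ be a $K3$ surface of degree $2$ and Picard rank $1$. Fix $k>6$ and a class $b$ of square $2$ in a unimodular hyperbolic plane of $H^\perp$. Let $X$ be the moduli space of stable sheaves with Mukai vector $(0,H,0)$, twisted by the $B$-field $b/k$. By \cite{Y}, $X$ is of $K3^{[2]}$-type and $\Pic(X)$ is generated by $\lambda=(k,b,0)$ and $f=(0,0,-1)$. We have
\[
(\lambda,\lambda)=2,\qquad(\lambda,f)=k,\qquad(f,f)=0.
\]
We choose signs so that $f$ is the class of the support fibration $X\rightarrow|H|=\PP^2$. The lattice represents neither $-2$ nor $-10$, so $\lambda$ is ample. We call such $(X,\lambda)$ {\em special}. For each $k$ they are dense in a divisor of the moduli space of polarized fourfolds of degree $2$. These divisors are distinct, so special fourfolds are Zariski dense.

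All curves in $|H|$ are integral. Let $X'\rightarrow\PP^2$ be their relative compactified Jacobian, again of $K3^{[2]}$-type, and let $f'$ be the pullback of $\OO(1)$. The fibrations $X$ and $X'$ are \'etale locally isomorphic. Arinkin's Poincar\'e sheaves glue to a Cohen--Macaulay twisted sheaf $P$ on $X\times_{\PP^2}X'$, flat over both factors. It defines an equivalence
\[
\Phi:D^b(X)\rightarrow D^b(X',\theta)
\]
for some Brauer class $\theta$ \cite{Ar,ADM,Bo2}. We fix a $B$-field lift of $\theta$ to define Chern characters.

Identify $H^*(X,\QQ)$ with the traceless part of ${\rm Sym}^2\widetilde H(X,\QQ)$ as in \cite[Sec. 5]{M}, and write $x^{(2)}$ for the traceless part of $x^2$. Then $[pt]=\beta^{(2)}$. By Taelman's theorem \cite{Ta} (see \cite{Bo2} for the twisted case), there is an isometry $\tilde\phi:\widetilde H(X,\QQ)\rightarrow\widetilde H(X',\QQ)$, such that $\Phi$ acts on cohomology by $x^{(2)}\mapsto\pm\tilde\phi(x)^{(2)}$.

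\subsection{An inequality for $ch_4$}
Set $\gamma:=5\lambda^2-c_2(X)/3$ and $w_s:=5(\lambda+s\beta)^{(2)}$. Then $w_s$ is the sum of $\gamma+\frac{5s}{3}\lambda^3$ and a multiple of $[pt]$, and
\begin{equation}\label{eq-gamma}
\textstyle\int_X\gamma xy=10(\lambda,x)(\lambda,y),\qquad x,y\in H^2(X,\QQ).
\end{equation}
Call a pure two-dimensional sheaf $F$ {\em admissible}, if every irreducible component of its support has class a multiple of $\gamma$.

On a resolution of such a component, the class $f-\frac k2\lambda$ has square zero and is orthogonal to $\lambda$, by (\ref{eq-gamma}). It is numerically trivial, by the Hodge index theorem. So the support of $F$ is finite over $\PP^2$, and every curve in it has class proportional to $\lambda^3$. Riemann--Roch for the support gives
\[
v(F)=m\,w_{s}+c\,[pt],
\]
for unique $m>0$, $s=s(F)$, and $c=c(F)$. The number $s$ is the $\lambda$-slope, up to normalization, and $c$ is additive among sheaves of equal slope.

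\begin{prop}\label{prop-inequality}
Let $F$ be admissible and slope-stable. Then $c(F)\leq0$. If $c(F)=0$, then $\Phi(F)$ is a twisted vector bundle, which is slope-stable and projectively hyperholomorphic with respect to $f'+th$, for $h$ ample and $0<t\ll1$. The ratio $c_1/{\rm rank}$ of $\Phi(F)$ depends only on $s(F)$.
\end{prop}

\begin{proof}
The $S_2$-hull of $F$ is Cohen--Macaulay and slope-stable. It has larger $c$, unless it equals $F$. We may thus assume that $F$ is Cohen--Macaulay.

\underline{Step 1:} The functor $\Phi$ is exact on sheaves finite over $\PP^2$, as $P$ is flat over $X$. The sheaf $p_X^*F\otimes P$ is Cohen--Macaulay of dimension $4$ and finite over $X'$. So $E:=\Phi(F)$ is locally free. Embedding in the hull shows that every admissible sheaf has a torsion free transform.

A point transforms to a rank one sheaf on a fiber, with Chern character $f'^2+\cdots$. Hence $\tilde\phi(\beta)\in\QQ f'+\QQ\beta$. As $E$ has positive rank,
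\[
\tilde\phi(\lambda+s\beta)\in a(\alpha+\mu+\rho sf')+\QQ\beta,
\]
with $a\neq0$, $\mu\in H^2(X',\QQ)$, and $\rho\in\QQ$ independent of $s$. The transform of an admissible sheaf of slope $s$ therefore has $c_1/{\rm rank}=\mu+\rho sf'$. An inclusion $F(-\lambda)\subset F$ shows that $\rho>0$.

Multiplication by $\exp(-\mu-\rho sf')$ moves $\tilde\phi(\lambda+s\beta)$ into $\QQ\alpha+\QQ\beta$. The $SO(H^2)$-invariant classes in $H^4$ are the multiples of $c_2$. So $\kappa(E):=ch(E)\exp(-c_1(E)/{\rm rank}(E))$ satisfies
\begin{equation}\label{eq-kappa}
\kappa_2(E)\in\QQ\,c_2(X')+c(F)f'^2.
\end{equation}

\underline{Step 2:} We prove stability. Up to a positive factor, the slope with respect to $f'+th$ is the Beauville--Bogomolov pairing of $c_1/{\rm rank}$ with $f'+th$. The pairing with $f'$ measures the slope on the generic fiber. On the geometric generic fiber $E$ is homogeneous, hence semistable.

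Let $E'\subset E$ be a saturated subsheaf of smaller positive rank. The $f'$-slopes of such subsheaves form a discrete set, and their $h$-slopes are bounded above. So for small $t$ those of smaller $f'$-slope do not destabilize.

Suppose that the $f'$-slopes are equal. On the geometric generic fiber, the Jordan--H\"older factors of $E'$ and $E/E'$ are then degree zero line bundles tensored with ideals of finite subschemes. The subschemes are empty, since $ch_2(E)$ vanishes there. So $E'$ and $E/E'$ are homogeneous on that fiber. By Mukai's equivalence between homogeneous bundles and sheaves of finite length, $E'$ agrees generically with $\Phi(F')$, for a saturated subsheaf $F'\subset F$. As $\Phi(F/F')$ is torsion free, $E'=\Phi(F')$. Now $s(F')<s(F)$ and $\rho>0$, so $E'$ does not destabilize.

\underline{Step 3:} We follow \cite{V1}. Let $\omega_I,\omega_J,\omega_K$ be the hyper-K\"ahler triple with $[\omega_I]=f'+th$. The bundle $\PP(E)$ has a Hermite--Einstein connection, whose curvature is a primitive $(1,1)$-form. Write it as $\Theta_0+\Theta_1$, with $\Theta_0$ invariant under $SU(2)$ and $\Theta_1$ in the complement. With respect to $J$, the form $\Theta_0$ is primitive of type $(1,1)$ and $\Theta_1$ has type $(2,0)+(0,2)$. The pointwise Hodge--Riemann relations give
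\[
\textstyle\int_{X'}\kappa_2(E)(\omega_J^2-\omega_I^2)=c_0\|\Theta_1\|^2,\qquad c_0>0.
\]
The left side equals $-2c(F)(f',\omega_I)^2$, by (\ref{eq-kappa}). So $c(F)\leq0$, and equality forces $\Theta_1=0$.
\end{proof}

\subsection{The local structure of the moduli space}
Let $\mathbf M$ be the moduli space of $\lambda$-semistable sheaves on $X$ with Mukai vector $m\,w_s$. Let $\sigma$ be the symplectic form of $X'$. The formula
\begin{equation}\label{eq-form}
\textstyle(y,z)\mapsto\int_{X'}{\rm tr}(\Phi(y)\Phi(z))\,\sigma^2\bar\sigma,\qquad y,z\in\Ext^1(F,F),
\end{equation}
defines a $2$-form on every smooth base of a family of sheaves, compatibly with base change.

\begin{thm}\label{thm-local}
Let $X$ be special. Let $N$ be a reduced irreducible component of $\mathbf M$, whose general point is a stable sheaf with Yoneda algebra having property {\rm(I)}. Let $F\in N$ be admissible, and either stable or the sum of two non-isomorphic stable sheaves. Then, near each point over $F$, the normalization of $N$ is isomorphic to $T/\Gamma$, for a linear subspace $T\subset\Ext^1(F,F)$ and $\Gamma$ as in Proposition \ref{prop-cone}. The form {\rm(\ref{eq-form})} extends to a non-degenerate $2$-form on this orbifold chart.
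\end{thm}

\begin{proof}
\underline{Step 1:} The Jordan--H\"older factors of $F$ for slope-stability have $c\leq0$, and these numbers add up to $0$. So they all vanish, and the stable summands of $F$ are slope-stable with $c=0$. Set $E:=\Phi(F)$. By Proposition \ref{prop-inequality}, the bundle of algebras ${\mathcal E}nd(E)$ has a hyperholomorphic connection. Let $D$ be its Dolbeault algebra and $\A:=H^\bullet(D)=\Ext^\bullet(F,F)$.

Set $(a\otimes\omega)^*:=a^\dagger\otimes J\bar\omega$ on $D$. Conjugating $\bar\partial$ by $*$ gives, up to sign, a differential $\bar\partial_J$. It anticommutes with $\bar\partial$ and has the same Laplacian, which commutes with the Lefschetz operators of $\bar\sigma$ \cite{V1}. So $*$ and the Lefschetz decomposition pass to $\A$.

Normalize $L\in\CC\bar\sigma$ so that $L=e_1e_1^*+e_2e_2^*$ in a unitary frame $e_1,e_1^*,e_2,e_2^*$ of $(0,1)$-forms. Let $\tau(u)$ be the integral of the function ${\rm tr}(u)/L^2$. The sign conditions of Definition \ref{def-HR} hold pointwise. For instance, $e_1e_1^*L=L^2/2$ and $(e_1e_2)(e_1e_2)^*=-L^2/2$. Thus $\A$ is a Hodge--Riemann algebra, and $G={\rm Aut}(F)/\CC^*$.

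\underline{Step 2:} The $\bar\partial\bar\partial_J$-lemma gives $G$-equivariant quasi-isomorphisms of dg algebras $D\leftarrow\ker\bar\partial_J\rightarrow\A$ \cite{V1,MO}. Hence the equivariant semiuniversal deformation $F_R$ of $F$ has base $R=\widehat\OO_{C,0}$, and $\widehat\OO_{\mathbf M,F}=R^G$. Twisting the quasi-isomorphisms by the universal Maurer--Cartan element $x$ gives an isomorphism of algebras
\begin{equation}\label{eq-twist}
\Ext^\bullet(F_R,F_R)\cong H^\bullet(\A\otimes R,[x,\bullet]).
\end{equation}

A formal branch of $N$ at $F$ is the completion of $C_0\git G$, for a component $C_0$ of $C_{red}$. Localizing (\ref{eq-twist}) at its generic point shows that property (I) holds for general $x\in C_0$. If $x_+$ or $x_-$ vanished on $C_0$, then $x$ and $x_0$ would have the same image in the quotient, and the branch would consist of decomposable sheaves. So Proposition \ref{prop-cone} applies. The formal isomorphism yields an analytic one, by Artin approximation.

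The restriction of $F_R$ to the completion of $T$ makes (\ref{eq-form}) regular there. At the origin the form is a non-zero multiple of $\tau(yzL)$. It is non-degenerate on $T$, since $T^*=T$.
\end{proof}

\section{The Iliev--Manivel surfaces}
We describe the family of surfaces in terms of lagrangian subspaces, and show that all its members but one are reduced. We then compare its monodromy with that of a Lefschetz pencil.

\subsection{EPW sextics}
Let $V=\CC^6$ and $\Lambda_v:=v\wedge\wedge^2V$. For a lagrangian subspace $A\subset\wedge^3V$, let $Y_A\supset S_A$ be the degeneracy loci in $\PP(V)$ where $\dim(A\cap\Lambda_v)$ is at least $1$, respectively $2$. The following facts hold for general $A$ \cite{OG1,Fe,DK3,DK4}.

The subspace $A$ contains no decomposable vector, and $\dim(A\cap\Lambda_v)\leq2$ for all $v$. The surface $S_A$ is smooth and connected, of degree $40$ and irregularity $0$. Let $\K_A$ be the rank $2$ bundle on it with fibers $A\cap\Lambda_v$. The line bundle $\det(\K_A)(3)$ has order two. It defines an \'etale double cover $\widetilde S_A\rightarrow S_A$ of irregularity $10$.

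There is a double cover $\varphi:X_A\rightarrow Y_A$, with $X_A$ of $K3^{[2]}$-type and $\lambda:=\varphi^*\OO(1)$ of square $2$. The general such polarized fourfold arises in this way. The covering involution $\iota$ has fixed locus $Z\cong S_A$. Over $Y_A\setminus S_A$ the cover is \'etale, defined by the line bundle with fibers $(A\cap\Lambda_v)\otimes\OO(3)$. Finally, $v(\OO_Z)=w_{-3}$, by \cite[Sec. 7.2]{M}. In particular $[Z]=\gamma$.

The integral class $\gamma$ is primitive. Indeed, deform $(X_A,\lambda)$ to $(S^{[2]},H)$, and consider the surface of subschemes through a fixed point. It has degree $2$ on $H^2$ and $27$ on $c_2$, hence degree $1$ on $\gamma$.

\subsection{The family of surfaces}
Set
\[
B:=\{A'\ \mbox{lagrangian}:\dim(A\cap A')\geq9\}.
\]
This Schubert variety is the cone over the second Veronese embedding of $\PP(A^*)$, with vertex $A$. So $B\cong\PP(1^{10},2)$. For $A'\neq A$ we write $W:=A\cap A'$. Clearly $S_{A'}\subset Y_A$. Set
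\[
\Z^\circ:=\{(x,A')\in(X_A\setminus Z)\times B:\varphi(x)\in S_{A'}\}.
\]

\begin{lem}\label{lem-family}
Let $A$ be general.
\begin{enumerate}
\item $\Z^\circ$ is a $\PP^8$-bundle over $X_A\setminus Z$.
\item For every $A'\in B$ the scheme $S_{A'}$ is a surface, smooth outside $S_A$ and finitely many planes.
\item The cycles $[S_{A'}]$ identify $B$ with the normalization of a subvariety of the Chow variety of $\PP(V)$. If $A'\neq A$, then $S_A\not\subset S_{A'}$.
\item For general $A'\in B$ the map $\widetilde S_{A'}\rightarrow Y_A$ lifts to an immersion $\nu:\widetilde S_{A'}\rightarrow X_A$, which is injective outside a finite set.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\ell_v:=A\cap\Lambda_v$ be a line. If $v\in S_{A'}$, then $\ell_v\subset W$. Conversely, given a hyperplane $W\subset A$ containing $\ell_v$, the space $W^\perp\cap\Lambda_v$ has dimension $2$. So $W+(W^\perp\cap\Lambda_v)$ is the unique $A'\supset W$ with $v\in S_{A'}$.

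(2) Every component has codimension at most $3$. Points with $\dim(A'\cap\Lambda_v)\geq3$ lie in $S_A$. The intersection $\PP(A')\cap Gr(3,V)$ misses the hyperplane $\PP(W)$, so it is finite and determines finitely many planes in $\PP(V)$.

At any other point $v$, the pencil $\Pi:=A'\cap\Lambda_v\subset\wedge^2(V/v)$ has no decomposable element. The scheme $S_{A'}$ is smooth of codimension $3$ at $v$ if the wedge product ${\rm Sym}^2\Pi\rightarrow\wedge^4(V/v)$ is injective. A non-zero element of its kernel factors as $\eta\eta'$ with $\eta\wedge\eta'=0$. Here $\eta$ has rank $4$, and $\eta'$ is independent of $\eta$. Then $\eta'$ lies in the exterior square of the four-dimensional support of $\eta$. But every pencil in $\wedge^2\CC^4$ contains a decomposable element.

(3) An equidimensional family over a normal base defines a morphism to the Chow variety. It is non-constant by (1), hence finite, as $B$ has Picard number one. The isotropy of $\Lambda_v$ gives
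\begin{equation}\label{eq-intersection}
S_A\cap S_{A'}=\{v\in S_A:A\cap\Lambda_v\subset W\}.
\end{equation}
If $S_A\subset S_{A'}$, the same would hold for the whole line of lagrangians containing $W$. All the cycles have degree $40$, so that line would be contracted. Hence $S_A\not\subset S_{A'}$. Equivalently, the fibers of $\K_A$ span $A$.

The incidence relation is symmetric. So for general $A'\in B$ the subspace $A'$ is general, and $W$ is the kernel of a general $\xi\in A'^*$. The section $\xi$ of the globally generated bundle $\K_{A'}^*$ has finitely many zeros, which form $S_A\cap S_{A'}$. Away from them its kernel is $\ell_v$.

If $\xi'\in A'^*$ kills all these lines, then $\xi'=g\xi$ on $\K_{A'}$, for a function $g$ which is regular outside a finite set and hence constant. So $\xi'\in\CC\xi$, and the lines $\ell_v$ span $W$. By the proof of (1), the surface $S_{A'}$ determines $A'$.

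(4) Outside the finite set $S_A\cap S_{A'}$, the line bundle $\ker\xi$ is isomorphic to $\det\K_{A'}$. The two double covers therefore agree there. The lift extends, since $\varphi$ is finite. It is an immersion, because its composition with $\varphi$ is one.
\end{proof}

Let $U\subset B\setminus\{A\}$ be a small dense affine open subset. The surfaces $\widetilde S_{A'}$ form a smooth family $\Z\rightarrow U$, which agrees with $\Z^\circ|_U$ outside codimension $2$.

Consider a curve germ in $B$ through $A$ meeting $U$. After a finite base change, the $\widetilde S_{A'}$ form a smooth family over the whole germ, and $\nu$ extends, as $\varphi$ is finite. Thus
\begin{equation}\label{eq-limit}
\nu\ \mbox{ specializes to the double cover }\ \widetilde S_A\rightarrow Z\subset X_A.
\end{equation}
In particular $\nu_*[\widetilde S_{A'}]=2\gamma$. For any $A'\in B$ let $Z_{A'}$ be the specialization of these cycles. It is the unique $\iota$-invariant cycle with $\varphi_*Z_{A'}=2[S_{A'}]$.

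\begin{lem}\label{lem-generic}
The following hold for $A$ in a dense Zariski open set.
\begin{enumerate}
\item Each component of each $Z_{A'}$ is lagrangian, of class $\gamma$ or $2\gamma$. For $A'\neq A$ the scheme $S_{A'}$ is generically smooth and the cycle $Z_{A'}$ is reduced.
\item The preimage in $\Z^\circ$ of every prime divisor of $B$ is irreducible.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The relative Chow variety of surfaces of degree at most $80$ is of finite type. Remove the images of its non-dominant components. Then every such surface deforms to a very general $X_A$, so its class lies in $\QQ\lambda^2+\QQ c_2$.

The integral of $\sigma_X\bar\sigma_X$ is non-negative on each component of $Z_{A'}$, and it vanishes on $\gamma$ by (\ref{eq-gamma}). So the components are lagrangian, with class proportional to the primitive class $\gamma$. They have degree at least $40$, so $S_{A'}$ contains no plane. Now apply Lemma \ref{lem-family}(2),(3) and the fact that $\varphi$ is \'etale off $Z$.

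(2) The condition is constructible in $A$, so we may assume $\Pic(X_A)=\ZZ\lambda$. Then $\Pic(\Z^\circ)$ has rank two, and $\lambda$ is not torsion on the generic fiber over $B$. So a multiple of a vertical prime divisor differs from a pullback by the divisor of a rational function. That function is a unit on the general fiber, which is a projective surface minus a finite set. Hence it comes from $B$.
\end{proof}

\subsection{Monodromy}
Let $J:=\Pic^0(\Z/U)$.

\begin{lem}\label{lem-monodromy}
There is a morphism $\PP^1\rightarrow B$, which meets each component of $B\setminus U$, is transversal to $B\setminus U$, and parametrizes a Lefschetz pencil of Gushel--Mukai threefolds $G_t$. Over a dense open subset of $\PP^1$ the fibers $J_t$ are their intermediate Jacobians, and
\[
H_1(J_t,\ZZ)\cong H_3(G_t,\ZZ)\otimes\epsilon
\]
as local systems, for a character $\epsilon$ with values $\pm1$. The monodromy on $H_3(G_t,\ZZ)$ is generated by transvections in primitive vectors, has trivial coinvariants, and is Zariski dense in $Sp_{20}$.
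\end{lem}

\begin{proof}
We use the following results of Debarre and Kuznetsov. A hyperplane $V_5\subset V$ with $\dim(A\cap\wedge^3V_5)=1$ determines a smooth Gushel--Mukai fourfold, which has no odd integral homology \cite{DK1,DK2}. Its hyperplane sections are parametrized by $\eta\in\PP(\wedge^3V_5/A\cap\wedge^3V_5)=\PP^8$, and their lagrangians are $A'=(A\cap\eta^\perp)+\CC\eta$ \cite{DK1}. For general $A'$ the intermediate Jacobian of the section is the Albanese variety of $\widetilde S_{A'}$ \cite[Theorem 1.1]{DK4}. Being principally polarized, it is isomorphic to $\Pic^0(\widetilde S_{A'})$.

As $V_5$ varies, these $\PP^8$'s form the variety $\Z^\circ$ of the dual lagrangian $A^\perp\subset\wedge^3V^*$. Its map to $B$ has generically smooth two-dimensional fibers, by Lemma \ref{lem-generic}(1) for $A^\perp$. So the preimage of the divisor $B\setminus U$ is reduced. A general line in a general $\PP^8$ is thus a Lefschetz pencil transversal to it. It meets every component, since all divisors on $B$ are ample.

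The vanishing cycles are conjugate and generate the unimodular lattice $H_3(G_t,\ZZ)$. Hence they are primitive and the coinvariants vanish. Zariski density is the Kazhdan--Margulis theorem. The very general $J_t$ therefore has automorphism group $\pm1$. Two families of such abelian varieties with isomorphic fibers differ by a quadratic twist.
\end{proof}

\section{The moduli space is a symplectic orbifold}\label{sec-orbifold}
We construct $M_A$ with its fibration, and verify the hypotheses of Theorem \ref{thm-local}. Set $X:=X_A$ and let $\mathbf M$ be the moduli space of semistable sheaves with Mukai vector $2w_{-3}$.

\begin{lem}\label{lem-Yoneda}
The map $L\mapsto\nu_*L$ is an open embedding of $J$ in the smooth locus of $\mathbf M$. The algebra $\Ext^\bullet(\nu_*L,\nu_*L)$ has property {\rm(I)}.
\end{lem}

\begin{proof}
The sheaf $F:=\nu_*L$ is pure of multiplicity one on an integral surface, so it is stable. Its Mukai vector is $2v(\OO_Z)$, by (\ref{eq-limit}). The map $J\rightarrow\mathbf M$ is injective, by Lemma \ref{lem-family}(3).

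Set $\widetilde S:=\widetilde S_{A'}$. Its normal bundle is $\Omega^1_{\widetilde S}$, and distinct branches meet in isolated points. So ${\mathcal E}xt^q(F,F)=\nu_*\Omega^q_{\widetilde S}$ for $q=0,1$. The same holds for $q=2$, up to a direct summand of finite length. The local-to-global spectral sequence gives $\dim\Ext^1(F,F)\leq20=\dim J$. Hence equality holds, $\mathbf M$ is smooth along $J$, and the Yoneda product on $\Ext^1$ is alternating.

Equality also shows that no differential hits total degree $2$. The spectral sequence is multiplicative, so it remains to prove that the cup product $\wedge^2H^1(\widetilde S,\CC)\rightarrow H^2(\widetilde S,\CC)$ is injective. Its kernel is monodromy invariant. By Lemma \ref{lem-monodromy} the source is the sum of two non-isomorphic irreducible representations, the line of the polarization and its complement. The first injects, as the Albanese map is not constant. The surfaces cover $X$, so global sections generate the normal bundle at a general point. Thus $\wedge^2H^{1,0}(\widetilde S)$ has non-zero image, and the second summand injects too.
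\end{proof}

Let $M=M_A$ be the normalization of the closure of $J$. The morphism $F\mapsto\varphi_*[F]$ to the Chow variety lifts to a morphism $p:M\rightarrow B$, by Lemma \ref{lem-family}(3). A sheaf over $A'$ has cycle $Z_{A'}$, and $p^{-1}(U)=J$.

{\em Until Section \ref{sec-general} we assume that $X$ is special.} This is compatible with any dense Zariski open condition on $A$.

\begin{prop}\label{prop-orbifold}
$M$ is a symplectic orbifold, with singularities of the form $\CC^{20-2b}\times(\CC^{2b}/\pm1)$. The fiber $p^{-1}(A)$ contains at least $2^{20}$ isolated singular points of $M$.
\end{prop}

\begin{proof}
All sheaves in $M$ are admissible, by Lemma \ref{lem-generic}(1). A polystable one which is not stable is a sum $F_1\oplus F_2$, with each $F_i$ of class $\gamma$. If it lies over $A'\neq A$, the two supports differ, since $Z_{A'}$ is reduced.

Suppose it lies over $A$. The $F_i$ are Cohen--Macaulay, by the proof of Proposition \ref{prop-inequality}, so they are line bundles on $Z$. As $Z$ is regular, $\Ext^1(F_i,F_i)=0$. They cannot be isomorphic, for then $F_1\oplus F_2$ would be an isolated point of $\mathbf M$.

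So Theorem \ref{thm-local} applies at every point. The resulting $2$-form is closed, as $M$ is a projective orbifold. At a decomposable point over $A$ the element $-1\in G$ acts on all of $\Ext^1(F,F)$ by $-1$. It preserves $T$, and the singularity is $\CC^{20}/\pm1$.

The covering involution acts by $-1$ on $\Pic^0(\widetilde S_A)$, since $S_A$ is regular. So each of the $2^{20}$ line bundles $L\in\Pic^0(\widetilde S_A)$ of order dividing two descends to $Z$. Its pushforward is a sum of two line bundles, each pulling back to $L$. These are distinct points of the closure of $J$, by (\ref{eq-limit}).
\end{proof}

\section{The topology of the moduli space}\label{sec-topology}
We determine the fibers of $p$ in codimension one, compute the fundamental group and $H^2$, and pass from special to general $A$.

\subsection{Fibers in codimension one}
The components of the singular locus of $M$ are smooth, symplectic, and disjoint. Blowing up those of codimension $2$ gives a symplectic orbifold $\widehat M$ with a morphism $\hat p:\widehat M\rightarrow B$.

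The monodromy invariants in $H^2(J_t,\CC)$ are spanned by the polarization. So the general fiber of $\hat p$ is lagrangian, and $\hat p$ is equidimensional \cite{Mat}. Functions pulled back from $B$ Poisson commute. They still do on each component of the singular locus of $\widehat M$, and these have dimension at most $16$. Hence the singular locus of $\widehat M$ maps to a subset of $B$ of dimension at most $8$.

\begin{lem}\label{lem-codim-one}
The character $\epsilon$ is trivial, and $\hat p^{-1}(D)$ is irreducible for every prime divisor $D\subset B$. Consequently $\widehat M=M$.
\end{lem}

\begin{proof}
Let $D$ be a component of $B\setminus U$. Restrict $\widehat M$ to a general curve germ $\Delta$ transversal to $D$. The total space $\widehat M_\Delta$ is smooth with trivial canonical bundle, and it has a section. By Lemma \ref{lem-monodromy} its monodromy is $\pm\mathsf T$, where $\mathsf T$ is the identity or a transvection in a primitive vector.

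A family of principally polarized abelian varieties with monodromy $\mathsf T$ has a smooth model over $\Delta$ with trivial canonical bundle and integral central fiber. It is an abelian scheme or Mumford's rank one degeneration \cite{Mum}. Terminal models with torsion canonical class are isomorphic in codimension one. So if the sign is $+$, the central fiber of $\widehat M_\Delta$ is irreducible.

Suppose that the sign is $-$. Pull back the above model of the quadratic twist by $t=s^2$, and blow up the locus of $A_1$-singularities, if any. The composition of $s\mapsto-s$ with fiberwise inversion has finitely many fixed points. The quotient is terminal, has torsion canonical class, and is birational to $\widehat M_\Delta$. All components of its central fiber have multiplicity $2$. The same then holds for $\widehat M_\Delta$, contradicting the existence of a section.

So $\epsilon$ is unramified over $B\setminus U$. It is unramified over $U$ as well, since $-\mathsf T\neq1$. Hence it is trivial. Finally, an exceptional divisor of $\widehat M\rightarrow M$ would dominate some divisor $D$, and would be a second component of $\hat p^{-1}(D)$.
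\end{proof}

\subsection{The fundamental group and the second cohomology}
\begin{prop}\label{prop-topology}
$M_{reg}$ is simply connected, $b_2(M)=24$, and $h^{2,0}(M)=1$.
\end{prop}

\begin{proof}
The group $\pi_1(J)=H_1(J_t,\ZZ)\rtimes\pi_1(U)$ surjects onto $\pi_1(M_{reg})$. The zero section extends to a morphism $B^\circ\rightarrow M_{reg}$, where $B^\circ$ is the complement in $B\setminus\{A\}$ of a subset of codimension at least $2$. Now $B\setminus\{A\}$ is a line bundle over $\PP^9$, so $B^\circ$ is simply connected. Hence $\pi_1(M_{reg})$ is a quotient of the coinvariants of $H_1(J_t,\ZZ)$. These vanish, by Lemmas \ref{lem-monodromy} and \ref{lem-codim-one}.

We use rational coefficients below. The map $H^2(M)\rightarrow H^2(J)$ has image $W_2H^2(J)$. Its kernel is spanned by the components of $M\setminus J$, so it is one-dimensional, by Lemma \ref{lem-codim-one}. The smooth projective families $J$ and $\Z$ have isomorphic variations $R^1$, and their Leray spectral sequences degenerate. We have $W_2H^2(U)=0$. Setting $N:=W_2H^1(U,R^1)$, we get exact sequences of Hodge structures
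\begin{gather*}
0\rightarrow N\rightarrow W_2H^2(J)\rightarrow\QQ(-1)\rightarrow0,\\
0\rightarrow N\rightarrow W_2H^2(\Z)\rightarrow H^2(\widetilde S_{A'}).
\end{gather*}

By Lemma \ref{lem-family}(1), $H^2(\Z^\circ)=H^2(X)\oplus H^2(B)$. It surjects onto $W_2H^2(\Z)$ with kernel $H^2(B)$, by Lemma \ref{lem-generic}(2). So $W_2H^2(\Z)=H^2(X)$. The kernel of $\nu^*:H^2(X)\rightarrow H^2(\widetilde S_{A'})$ is $\lambda^\perp$, by (\ref{eq-gamma}), the vanishing of $\nu^*\sigma_X$, and the Hodge index theorem. We conclude that $N\cong\lambda^\perp$ and
\[
H^2(M,\QQ)\cong\lambda^\perp\oplus\QQ(-1)^{\oplus2}.
\]
The right side has dimension $24$ and $h^{2,0}=1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec-general}
For special $X_A$, with $A$ in a dense Zariski open set, the theorem follows from Propositions \ref{prop-inequality}, \ref{prop-orbifold}, and \ref{prop-topology} and Lemmas \ref{lem-monodromy} and \ref{lem-codim-one}.

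The construction of $p:M_A\rightarrow B$ did not use that $X_A$ is special. Carry it out with the relative moduli space, over a smooth irreducible base which dominates the lagrangian Grassmannian. After shrinking the base we get a flat projective family with fibers $M_A$, and some fiber comes from a special $X_A$ as above.

That fiber has quotient singularities in codimension at least $4$, and these are rigid \cite{Sch}. Rigidity is Zariski open, so the family is locally trivial over a dense open subset. Over it the types of singularities, the topology of the pair $(M_A,(M_A)_{reg})$, and the Hodge numbers are constant. Non-degeneracy of the $2$-form is also a Zariski open condition. The theorem thus holds for general $A$.\qed

\end{document}
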